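\documentclass[11pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[locally moving groups of slow growth]{a locally moving group of slow
growth is residually finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated, locally moving group of homeomorphisms of
the Cantor set is residually finite if it grows no faster than
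$\exp(n^{1/12})$. In particular, simple groups of this kind satisfy
Grigorchuk's gap conjecture, with exponent $1/12$.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group of polynomial growth is virtually
nilpotent~\cite{gromov}. Grigorchuk's gap conjecture~\cite{gri91, gri14}
predicts that much less is needed: for some $\beta>0$, growth at most
$\exp(Cn^\beta)$ should have the same consequence. (The strong form of the
conjecture puts the threshold at $\exp(\sqrt n)$.) It is enough to treat
residually finite groups and simple groups~\cite{bm}, see also~\cite{gri14,
gri26}. Much is known on the first side. The conjecture holds for residually
nilpotent groups~\cite{gri89, lm}, for residually soluble
groups~\cite{wilson}, and, with an exponent depending on the degree, for groups
acting faithfully on a regular rooted tree~\cite{emst}. The last paper also
deduces the whole residually finite case from Babai's conjecture on the
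diameter of finite simple groups. These proofs take place in finite quotients,
so they say nothing about infinite simple groups. For those, the best general
lower bound that we know in the literature is the bound
$n^{c(\log\log n)^c}$ of Shalom and Tao~\cite{st}.

Simple groups of intermediate growth exist~\cite{nek18}. The known ones are
alternating full groups in the sense of~\cite{nek19}: they act on the Cantor
set, and they contain elements supported in any open set. In a full group, an
element can be cut along a clopen set. This produces subgroups of lamplighter
type, and with them a lower bound $\exp(\sqrt n)$ for the growth. One could
still hope to find a counterexample among groups that have elements of small
support but in which nothing can be cut. We show that this fails as soon as
every point is moved by elements of arbitrarily small support. This settles the
conjecture for one class of simple groups and not in general. Simple groups
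with no such action remain out of reach, and our exponent is $1/12$ rather than
$1/2$.

We fix some notation before giving the statement. The support $\supp g$ of a
transformation $g$ is the set of points that it moves. The support of a group
$L$ of transformations is the union of the supports of its elements, and $L_A$
is the subgroup of elements supported in $A$. A group $L$ of homeomorphisms is
\emph{locally moving} if, for every open set $A$ and every $x\in A$, some
element of $L_A$ moves $x$. A finitely generated group $G$ always comes with a
finite symmetric generating set $\Sigma$. We write $\abs{g}$ for the word
length, $B(r)$ for the ball of radius $r$, and $[a,b]=a^{-1}b^{-1}ab$.

\begin{thm}
\label{thm:main} Let $G$ be a finitely generated, locally moving group of
homeomorphisms of the Cantor set. Assume that, for some $C$ and all $n\geq 1$,
\begin{equation}
\label{eq:slow}
  \abs{B(n)} \leq \exp(Cn^{1/12}).
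\end{equation}
Then $G$ is residually finite. In particular, a simple group of this kind
cannot satisfy~\eqref{eq:slow}.
\end{thm}

\begin{rmk}
The terminology is borrowed from~\cite{bmrt}. The condition is stronger than
being micro-supported, since the point to be moved is prescribed. It holds for
weakly branch groups, for locally dense actions in the sense of Rubin, and for
any group of homeomorphisms containing the alternating full group of a minimal
action.

Theorem~\ref{thm:main} can be combined with the following result
of~\cite{emst}. Let $\theta\geq 1$, and let $G$ be finitely generated and
residually finite. Suppose that each non-abelian composition factor $T$ of a
finite quotient of $G$ has diameter at most $(\log\abs{T})^\theta$, for every
generating set. If $G$ has growth at most $\exp(Cn^{1/(20+10\theta)})$, then
it is virtually nilpotent. A locally moving group is never virtually nilpotent,
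because it has no nontrivial abelian normal subgroup
(Lemma~\ref{lem:double}). Hence Babai's conjecture implies the gap conjecture
for all locally moving groups on the Cantor set. The implication is
unconditional when the factors $T$ have bounded rank, with an exponent
depending on this rank.
\end{rmk}

Our method comes from Gou\"ezel's proof~\cite{gouezel} that two typical
interval exchange transformations satisfy a relation. He starts from an element
of small support and repeatedly takes commutators, keeping track of the measure
of the support and ignoring its shape. Each step doubles the word length and
multiplies the measure by a small constant. On the other hand, a diophantine
condition bounds the measure of the support of a nontrivial element from below
by a negative power of its length. So the process has to reach the identity.
Our first observation is that slow growth can replace the diophantine
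condition. Here is the simplest instance.

\begin{lem}
\label{lem:toy} Let $G$ be a finitely generated group acting minimally on a
compact space and preserving a probability measure $\mu$. Suppose that there
are elements $h_n$, acting nontrivially, with $\abs{h_n}\leq C2^n$ and
$\mu(\supp h_n)\leq 2^{-n}$. Then $\abs{B(r)}\geq 2^{c\sqrt r}$ for some $c>0$
and all large $r$.
\end{lem}
\begin{proof}
The supports of fewer than $2^n$ conjugates of $h_n$ do not cover the space, so
their union is not invariant. Conjugating one of them by a suitable generator,
we get an element that moves a point fixed by all of them. This yields $2^n$
conjugates of length at most $(C+2)2^n$, each outside the group generated by
the previous ones. Their $2^{2^n}$ ordered subproducts are distinct and have
length at most $(C+2)4^n$.
\end{proof}

Under~\eqref{eq:slow}, the shrinking process must therefore stop. There are
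elements $h$, with support of arbitrarily small measure $u$, such that every
word of comparable length is either trivial or has support of measure
comparable to $u$. In~\cite{gouezel}, reaching the identity is the goal. For us
it is the beginning of the argument: we have to extract a subgroup of finite
index from the fact that $h$ cannot be shrunk.

\medskip

Fix a clopen set $S$, and suppose that $h$ sends some points of $S$ out of $S$.
Commutators with fixed elements of small support show that these points
concentrate near a finite set. Moving one of the concentration points around,
we obtain many short elements whose supports overlap in a single set $I$, which
they all displace. Two such families, attached to $I$ and to $gI$, give a
commutator whose support is three times as large as $I\cap gI$. As nothing can
be shrunk, a translate of $I$ is either almost disjoint from $I$ or covers more
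than half of it. So $I$ behaves like a block of imprimitivity, up to errors and
for short words. Slow growth limits the number of blocks, and it turns the
approximate stabilizer of three blocks into a true subgroup of finite index.
This subgroup normalizes a group of small support, which is impossible unless
$G$ is residually finite.

\medskip

The argument needs every nontrivial element to move some translate of $S$. This
is automatic for simple groups. When it fails, there is a normal subgroup that
preserves all the translates of $S$. Supports can then be saturated under this
subgroup, and a simpler version of the same reasoning applies, with no error
terms.

\medskip

Section~\ref{sec:faithful} treats minimal actions for which $S$ detects all
elements, and already covers simple groups. Section~\ref{sec:general} removes
both restrictions.

\medskip

\textbf{Sources.} Besides~\cite{gouezel}, we use several known devices, all
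proved again below. Lemma~\ref{lem:comm} goes back to Jordan and Bochert. It
was used by Babai, Beals and Seress~\cite{bbs} to shrink supports in finite
symmetric groups. Lemma~\ref{lem:double} is the classical double commutator
trick. Lemma~\ref{lem:milnor} is a quantitative form of a lemma of
Milnor~\cite{milnor}, close to~\cite[Lemma~3.1]{emst}. Lemma~\ref{lem:schreier}
is a local form of Schreier's lemma, and the averaging in Lemma~\ref{lem:few}
is in the spirit of the quantitative Neumann lemma of~\cite{gmt}.

\section{The faithful case}
\label{sec:faithful}

Let $X$ be the Cantor set. This section deals with minimal actions that can be
read off a single clopen set, in the following sense.

\begin{definition}
A clopen set $S\subseteq X$ is faithful for a group $G$ of homeomorphisms if
the identity is the only element of $G$ that preserves every translate $gS$.
\end{definition}

\begin{thm}
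\label{thm:faithful} Let $G$ be a finitely generated, locally moving group of
homeomorphisms of $X$ satisfying~\eqref{eq:slow}. Assume that $G$ acts
minimally and has a faithful clopen set. Then $G$ is residually finite.
\end{thm}

A simple locally moving group acts minimally. Indeed, on a proper nonempty
closed invariant set it would act with a nontrivial kernel, hence trivially,
whereas it fixes no point. Any clopen set other than $\emptyset$ and $X$ is
then faithful. So Theorem~\ref{thm:faithful} contains the last assertion of
Theorem~\ref{thm:main}.

We begin with four general lemmas.

\begin{lem}
\label{lem:comm} Let $\phi,\psi$ be bijections of a set, and let
$A=\supp\phi\cap\supp\psi$. If $y\in A$ and $\phi y\notin\supp\psi$, then
$[\phi,\psi]$ moves $y$. Moreover,
\begin{equation*}
  \supp[\phi,\psi]\subseteq A\cup\phi^{-1}A\cup\psi^{-1}A,
\end{equation*}
with equality if $\phi A$ and $\psi A$ are disjoint from $A$.
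\end{lem}
\begin{proof}
In the first situation, $\psi\phi y=\phi y\neq\phi\psi y$. Next, let $y$ be
outside the set on the right. If $\phi$ moves $y$, then $\psi$ fixes $y$ and
$\phi y$, so $\phi\psi y=\psi\phi y$. The same holds if $\psi$ moves $y$, or if
neither does. Finally, assume that $\phi A$ and $\psi A$ miss $A$. Points of
$A$ are moved, by the first assertion. If $y=\phi^{-1}p$ with $p\in A$, then
$\psi y=y$, so $\phi\psi y=p\neq\psi\phi y$. The case of $\psi^{-1}A$ is
symmetric.
\end{proof}

In particular, if $\phi$ and $\psi$ preserve a measure $\mu$, then
\begin{equation}
\label{eq:three}
  \mu(\supp[\phi,\psi])\leq 3\mu(\supp\phi\cap\supp\psi).
\end{equation}

\begin{lem}
\label{lem:double} Let $L$ be a locally moving group of homeomorphisms of $X$.
\begin{enumerate}
\item If $A$ is open, every orbit of $L_A$ in $A$ is infinite.
\item A group of homeomorphisms that is normalized by $L$ and has support $X$
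is locally moving.
\item Two groups of homeomorphisms that are normalized by $L$ and have
intersecting supports do not commute.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $x\in A$. Choose successively $t_i\in L_A$ moving $x$ and supported
in a neighborhood of $x$ that avoids $t_1x,\dotsc,t_{i-1}x$. The points $t_ix$
are distinct.

Let $Z$ be open and $y\in Z$. Choose $a\in L_Z$ moving $y$, and then $b\in L_Z$
moving $y$ and fixing $ay$. By Lemma~\ref{lem:comm}, $[a,b]$ moves $y$. Since
$Z$ may be shrunk around $y$, the group $[L_Z,L_Z]$ is locally moving on $Z$.
The same construction, applied to this group, shows that it is not abelian.

Now let $\Gamma$ be normalized by $L$, and let $\gamma\in\Gamma$ move $x$. If
$Z$ is a small enough neighborhood of $x$, then $\gamma Z\cap Z=\emptyset$. For
$a,b\in L_Z$, the element $\gamma^{-1}a^{-1}\gamma$ is supported outside $Z$,
so $[a,b]=[[\gamma,a],b]\in\Gamma$. Thus $\Gamma$ contains $[L_Z,L_Z]$, and
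both (2) and (3) follow.
\end{proof}

For a subgroup $H$, let $\langle h^H\rangle$ denote the group generated by the
$H$-conjugates of $h$.

\begin{lem}
\label{lem:milnor} Let $G$ satisfy~\eqref{eq:slow}. There is a constant $C_1$
with the following property. Let $h\neq 1$, let $Y\subseteq B(D)$ be symmetric,
and let $H=\langle Y\rangle$. Then $\langle h^H\rangle$ is generated by
\begin{equation*}
  k\leq C_1\bigl(\abs{h}^{1/11}+D^{1/10}\bigr)
\end{equation*}
elements $yhy^{-1}$, where each $y$ is a product of at most $k$ elements of
$Y$.
\end{lem}
\begin{proof}
Start from $h_1=h$. As long as $\langle h_1,\dotsc,h_k\rangle$ is not
normalized by $H$, choose $h_{k+1}$ outside this group, of the form
$yh_iy^{-1}$ with $y\in Y$ and $i\leq k$. The products $h_1^{e_1}\dotsm
h_k^{e_k}$ with $e_i\in\{0,1\}$ are distinct, as one sees by looking at the
last index where two sequences of exponents differ. They have length at most
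$k(\abs{h}+2kD)$. By~\eqref{eq:slow}, $k^{11}\leq C'(\abs{h}+2kD)$ for a
constant $C'$. This gives the bound on $k$, and the process stops.
\end{proof}

\begin{lem}
\label{lem:schreier} Let $G$ act on a set containing an element $P$. Let $\sim$
be a $G$-invariant symmetric relation on the orbit of $P$, which is an
equivalence relation on $B(\rho)P$. Suppose that $B(N)P$ meets at most $N$
classes, where $2N\leq\rho$. Then:
\begin{enumerate}
\item there are at most $N$ classes in $B(\rho)P$;
\item there is a symmetric set $Y\subseteq B(2N)$, generating a subgroup of
finite index, such that $yP\sim P$ for every product $y$ of at most $\rho/2N$
elements of $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
For some $r<N$, the sets $B(r)P$ and $B(r+1)P$ meet the same classes. Choose
representatives $g_iP$ of these classes, with $g_i\in B(r)$ and $g_1=1$. For
each $i$ and each $s\in\Sigma$, there is $j$ with $sg_iP\sim g_jP$. By
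induction on $\abs{g}\leq\rho$, every $gP$ is equivalent to some $g_iP$. This
is (1).

Let $Y$ consist of the elements $g_j^{-1}sg_i$ obtained in this way and of
their inverses. By invariance, $yP\sim P$ for $y\in Y$. If moreover $y'P\sim P$
and $\abs{yy'}\leq\rho$, then $yy'P\sim yP\sim P$. This proves the assertion on
products. Finally, $\bigcup_i g_i\langle Y\rangle$ is stable under left
multiplication by $\Sigma$, so it is all of $G$.
\end{proof}

Let now $G$ be a locally moving group acting minimally on $X$ and
satisfying~\eqref{eq:slow}. It is amenable, so it preserves a probability
measure $\mu$. This measure has full support and no atoms. A nontrivial normal
subgroup of $G$ has support $X$. By Lemma~\ref{lem:double}, it is locally
moving and its centralizer in $G$ is trivial. Applying Lemma~\ref{lem:milnor}
with $Y=\Sigma$, we see that $X$ is covered by $O(\abs{h}^{1/11})$ translates
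of $\supp h$. Hence there is $c>0$ such that
\begin{equation}
\label{eq:gap}
  \mu(\supp h)\geq c\abs{h}^{-1/11}\qquad\text{for all } h\neq 1.
\end{equation}
This is our substitute for the diophantine condition.

We turn to the proof of Theorem~\ref{thm:faithful}. Let $S$ be a faithful
clopen set. Let $R$ be the intersection of the subgroups of finite index of
$G$, and assume for a contradiction that $R\neq 1$. Then $R$ is locally moving.
We first select elements at which the shrinking of supports has stopped.

\begin{lem}
\label{lem:extremal} There are elements $h_n\in G$ and numbers
$\ell_n\to\infty$ such that $h_nS\neq S$, $\abs{h_n}\leq\ell_n+o(\ell_n)$, and
the following holds with $u_n=\mu(\supp h_n)$. For every $K\geq 1$,
\begin{equation}
\label{eq:extremal}
  w\neq 1 \text{ and } \abs{w}\leq K\ell_n
  \quad\Longrightarrow\quad \mu(\supp w)\geq K^{-1/10}u_n.
\end{equation}
\end{lem}
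\begin{proof}
Among the nontrivial elements with support of measure at most $1/n$, let $h$
minimize $\mu(\supp h)\abs{h}^{1/10}$. Such elements exist, and the minimum is
attained because of~\eqref{eq:gap}. Put $\ell_n=\abs{h}$ and $u_n=\mu(\supp
h)$. Then $\ell_n\to\infty$, again by~\eqref{eq:gap}. If $\mu(\supp w)\leq
1/n$, then~\eqref{eq:extremal} follows from the choice of $h$. Otherwise
$\mu(\supp w)>u_n$.

Since $S$ is faithful, the normal subgroup $\langle h^G\rangle$ does not
preserve $S$. So one of the generators given by Lemma~\ref{lem:milnor} does not
preserve $S$. We take it for $h_n$. Its length is $\ell_n+O(\ell_n^{1/11})$ at
most.
\end{proof}

Let $V_n=\{y\in S: h_ny\notin S\}$. This set is nonempty, since otherwise
$S\setminus h_nS$ would be a nonempty open set of measure zero. After passing
to a subsequence, we may assume that the measures
$u_n^{-1}\mu|_{\supp h_n}$ and $u_n^{-1}\mu|_{V_n}$ converge weakly. Call the
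limits $\nu$ and $\lambda$. The measure $\nu$ has mass $1$, and $\lambda$ is
carried by $S$.

\begin{lem}
\label{lem:atom} There is a point $x\in S$ with $\lambda(\{x\})\geq 1/16$.
\end{lem}
\begin{proof}
Let $F=\{y:\nu(\{y\})\geq 1/4\}$, a set of at most four points. We claim that,
if $y_n\in V_n$ tends to $y$ along a subsequence, then $y\in F$. Let
$A\subseteq S$ be a clopen neighborhood of $y$, and let $t\in G_A$ move $y$.
For large $n$ in the subsequence, $y_n$ is moved by $t$ and by $h_n$, while
$h_ny_n\notin\supp t$. Hence $[h_n,t]\neq 1$ by Lemma~\ref{lem:comm}. Its
length is at most $3\ell_n$, so~\eqref{eq:three} and~\eqref{eq:extremal} give
\begin{equation*}
  3\mu(A\cap\supp h_n)\geq 3^{-1/10}u_n.
\end{equation*}
Thus $\nu(A)\geq 1/4$ for every such $A$, which proves the claim. In
particular, $\lambda$ is carried by $F$.

It remains to show that $\lambda$ has mass at least $1/4$. Choose $y_n\in V_n$
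and put $z_n=h_ny_n$. Along a subsequence, $y_n\to y\in S$ and $z_n\to z\notin
S$. By Lemma~\ref{lem:double}(1), there is $t\in G_S$ with $ty\notin F$. The
claim shows that $ty_n\notin V_n$ for large $n$, that is, $h_nty_n\in S$.
Consider $w_n=h_nth_n^{-1}t^{-1}$. It satisfies
\begin{equation*}
  w_nz_n=h_nty_n\in S,\qquad
  \supp w_n\setminus S\subseteq h_nS\setminus S=h_nV_n.
\end{equation*}
Let $t'\in G_{X\setminus S}$ move $z$. For large $n$, Lemma~\ref{lem:comm}
shows that $[w_n,t']$ moves $z_n$. This commutator has length at most
$5\ell_n$. By~\eqref{eq:three} and~\eqref{eq:extremal}, $3\mu(V_n)\geq
5^{-1/10}u_n$, and therefore $\lambda(X)\geq 1/4$.
\end{proof}

We now use the atom $x$ to build a family of elements whose supports meet in a
single set. Fix $\epsilon=10^{-6}$ and $m=10^6$. For measure-preserving
bijections of $X$, put $d(\phi,\psi)=\mu\{y:\phi y\neq\psi y\}$. This distance
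is invariant under left and right multiplication, and it bounds the measure of
the symmetric difference of the two supports. Relations between measurable sets
are understood up to null sets.

\begin{lem}
\label{lem:petals} There are $\tau_1,\dotsc,\tau_m\in R$ with the following
property. For every large $n$, there are disjoint Borel sets $I,Q_1,\dotsc,Q_m$,
elements $f_i\in G$ and measure-preserving bijections $\phi_i$ such that:
\begin{enumerate}
\item $u_n/20\leq\mu(I)\leq u_n/2$ and $\mu(Q_i)\leq 2u_n$;
\item $\supp\phi_i\subseteq I\cup Q_i$ and
$\phi_i^{-1}I=\tau_iI\subseteq Q_i$;
\item $d(f_i,\phi_i)\leq 8\epsilon u_n$ and
$\abs{f_i}\leq 4\ell_n+o(\ell_n)$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a clopen neighborhood $A\subseteq S$ of $x$ with
$\nu(A\setminus\{x\})<\epsilon$. By Lemma~\ref{lem:double}(1), there are
$t_1,\dotsc,t_{2m}\in R_A$ such that $x,t_1x,\dotsc,t_{2m}x$ are distinct. Let
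$Z\subseteq A$ be a clopen neighborhood of $x$ such that $Z,t_1Z,\dotsc,t_{2m}Z$
are disjoint. None of these choices depends on $n$.

For large $n$, the set $E=(A\setminus Z)\cap\supp h_n$ has measure at most
$\epsilon u_n$. Let $\eta$ be the identity on $E$, and the first return map of
$h_n$ to $X\setminus E$ elsewhere. It is a measure-preserving bijection, and it
agrees with $h_n$ outside $E\cup h_n^{-1}E$. Hence $d(h_n,\eta)\leq 2\epsilon
u_n$. Moreover, $\supp\eta\subseteq\supp h_n$, and $\eta$ is the identity on
$A\setminus Z$. Define
\begin{equation*}
  J=Z\cap\supp\eta,\qquad I=\{y\in Z:\eta y\notin Z\}\subseteq J.
\end{equation*}
Then $\eta I\subseteq X\setminus A$. The set $I$ contains $V_n\cap Z$, so
$\mu(I)\geq u_n/20$ for large $n$ by Lemma~\ref{lem:atom}. The sets $I$ and
$\eta I$ are disjoint subsets of $\supp h_n$, so $\mu(I)\leq u_n/2$.

Put $\eta_a=t_a\eta t_a^{-1}$. Given $i$, let $a=2i-1$ and $b=2i$, and consider
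$\chi=\eta_a\eta_b^{-1}$. The support of $\eta_a$ meets $A$ in $t_aJ$, and
likewise for $b$. So $\chi$ fixes the points of $A$ outside $Q_i=t_aJ\cup
t_bJ$. If $y\notin A\cup\eta I$, then $y$ and $\eta^{-1}y$ are both outside
$A$, where $t_a$ and $t_b$ act trivially, and so $\chi y=y$. If $y\in\eta I$,
then $\eta_a^{-1}y=t_a\eta^{-1}y$ belongs to $t_aZ$ and is fixed by $\eta_b$.
To sum up,
\begin{equation*}
  \supp\chi\subseteq\eta I\cup Q_i,\qquad \chi^{-1}(\eta I)=t_aI.
\end{equation*}
As $\eta$ is the identity on $Q_i$, the map
$\phi_i=\eta^{-1}\eta_a\eta_b^{-1}\eta$ satisfies (2), with $\tau_i=t_a$. Let
$f_i$ be given by the same formula with $h_n$ in place of $\eta$. There are
four occurrences of $\eta^{\pm1}$ in this formula, which gives (3).
\end{proof}

From here on, $n$ is large and we write $u=u_n$ and $\ell=\ell_n$. The next
lemma is where the impossibility of shrinking becomes a statement about the
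translates of $I$.

\begin{lem}
\label{lem:dichotomy} If $\abs{g}\leq\ell/10$, then $\mu(I\cap gI)$ is either
at most $30\epsilon u$ or at least $0.251u$.
\end{lem}
\begin{proof}
Let $a=\mu(I\cap gI)$, and assume that $a>30\epsilon u$. Since the $m$ sets
$Q_j$ are disjoint, we can choose first $j$ and then $i$ such that
\begin{equation*}
  \mu(I\cap gQ_j)\leq\epsilon u,\qquad
  \mu\bigl(Q_i\cap(gI\cup gQ_j)\bigr)\leq 3\epsilon u.
\end{equation*}
Put $f=f_i$ and $f'=gf_jg^{-1}$. By Lemma~\ref{lem:petals}, the supports of $f$
and $f'$ meet in a set of measure at most $a+20\epsilon u$.

Let us check that $f$ and $f'$ do not commute. Outside a set of measure
$16\epsilon u$, a point $y\in I\cap gI$ satisfies $fy=\phi_iy\in Q_i$ and
$f'y=g\phi_jg^{-1}y\neq y$. Moreover, $\mu(Q_i\cap\supp f')\leq 11\epsilon u$.
Since $a>27\epsilon u$, some $y$ is moved by $f$ and $f'$ and satisfies
$fy\notin\supp f'$. Lemma~\ref{lem:comm} gives $[f,f']\neq 1$.

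This commutator has length at most $16\ell+4\abs{g}+o(\ell)\leq 17\ell$.
By~\eqref{eq:three} and~\eqref{eq:extremal},
\begin{equation*}
  3a+60\epsilon u\geq 17^{-1/10}u>0.7532u.
\end{equation*}
Hence $a\geq 0.251u$.
\end{proof}

For two translates of $I$, write $P\sim P'$ if $\mu(P\cap P')\geq 0.251u$. This
relation is symmetric and $G$-invariant. It is reflexive, by the case $g=1$ of
the lemma. If $P\sim P'\sim P''$, then $\mu(P\cap P'')\geq 0.002u$, because
$\mu(P')\leq u/2$. By the lemma again, $\sim$ is an equivalence relation on
$B(\ell/20)I$, and two inequivalent sets there meet in measure at most
$30\epsilon u$.

Let $I_0=I$ and $I_i=\tau_iI$. These sets are disjoint. Consider the elements
\begin{equation*}
  \sigma=[f_1,f_2],\qquad \sigma'=f_5^{-1}[f_3,f_4]f_5.
\end{equation*}
If we replace each $f_i$ with $\phi_i$, the equality case of
Lemma~\ref{lem:comm} shows that their supports become $I_0\cup I_1\cup I_2$ and
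$I_3\cup I_4\cup I_5$. The true supports differ from these sets by at most
$48\epsilon u$ in measure. In particular $\sigma\neq 1$. We call
$gI_0,gI_1,gI_2$ the \emph{legs} of $g\sigma g^{-1}$, and $gI_3,gI_4,gI_5$ the
legs of $g\sigma'g^{-1}$.

\begin{lem}
\label{lem:commute} Consider two conjugates of $\sigma$ or $\sigma'$ by
elements of $B(\ell/100)$. If no leg of the first is equivalent to a leg of the
second, then they commute.
\end{lem}
\begin{proof}
Their supports meet in measure at most $(9\cdot 30+96)\epsilon u$.
By~\eqref{eq:three}, their commutator has support of measure less than $u/2$.
Its length is at most $100\ell$, and $100^{-1/10}>1/2$. It is trivial
by~\eqref{eq:extremal}.
\end{proof}

Inequivalent translates need not be disjoint, so the measure alone does not
bound the number of classes. We use the growth once more.

\begin{lem}
\label{lem:few} The number of classes in $B(\ell/50)I$ is at most
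$N=O(\ell^{1/11})$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:milnor}, there is an integer $k$ of order $\ell^{1/11}$ such
that $\langle\sigma^G\rangle$ is generated by at most $k$ conjugates of
$\sigma$ by elements of $B(k)$. Let $\mathcal P$ be the set of their legs, so
that $\abs{\mathcal P}\leq 3k$. The centralizer of $\langle\sigma^G\rangle$ is
trivial. By Lemma~\ref{lem:commute}, for every $g\in B(\ell/100)$, one of
$gI_0,gI_1,gI_2$ is therefore equivalent to a member of $\mathcal P$.

Let $N=20k$. There is $r\leq N^3$ with $\abs{B(r+1)}\leq(1+N^{-2})\abs{B(r)}$,
since otherwise $\abs{B(N^3)}\geq 2^N$, contrary to~\eqref{eq:slow}. Note that
$r=o(\ell)$. For $a\in\{0,1,2\}$ and a translate $P$ of $I$, let $p_a(P)$ be
the proportion of elements $g\in B(r)$ with $gI_a\sim P$. The first paragraph
shows that
\begin{equation}
\label{eq:cover}
  \sum_{a=0}^2\sum_{P\in\mathcal P}p_a(P)\geq 1.
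\end{equation}
By the choice of $r$, we have $\abs{p_a(sP)-p_a(P)}\leq N^{-2}$ for
$s\in\Sigma$. Suppose that $P\in\mathcal P$ and that $B(N)P$ contains $N$
inequivalent sets. The corresponding events are disjoint, and each has
probability at least $p_a(P)-1/N$. Hence $p_a(P)\leq 2/N$. If this were the
case for all $P\in\mathcal P$, the sum in~\eqref{eq:cover} would be at most
$18k/N<1$.

So $B(N)P$ meets at most $N$ classes for some $P\in\mathcal P$. By
Lemma~\ref{lem:schreier}(1), so does $B(\ell/40)P$, and this set contains
$B(\ell/50)I$.
\end{proof}

We can now finish the proof. Apply Lemma~\ref{lem:schreier} to the triple
$(I_0,I_1,I_2)$, with the coordinatewise relation, with $\rho=\ell/100$, and
with $N^3$ in place of $N$. We get a set $Y\subseteq B(2N^3)$ generating a
subgroup $H$ of finite index. Let $\Gamma=\langle\sigma^H\rangle$. By
Lemma~\ref{lem:milnor}, it is generated by elements $y\sigma y^{-1}$, where $y$
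is a product of $O(\ell^{1/11})$ elements of $Y$. These $y$ have length
$O(\ell^{4/11})$, and they satisfy $yI_a\sim I_a$ for $a=0,1,2$. So none of
the sets $yI_a$ is equivalent to $I_3$, $I_4$ or $I_5$. By
Lemma~\ref{lem:commute}, $\sigma'$ centralizes $\Gamma$.

Since $H$ has finite index, it contains $R$. Thus $R$ normalizes $\Gamma$ and
its centralizer, and Lemma~\ref{lem:double}(3) shows that $\supp\Gamma$ is
disjoint from $\supp\sigma'$. On the other hand, $\supp\Gamma$ is invariant
under $\tau_3\in R$, so it contains $\tau_3\supp\sigma$. Each of the sets
$\tau_3\supp\sigma$ and $\supp\sigma'$ contains $I_3$, apart from a subset of
measure at most $48\epsilon u$. As $\mu(I_3)\geq u/20$, they intersect. This
contradiction proves Theorem~\ref{thm:faithful}.

\section{The general case}
\label{sec:general}

We now deduce Theorem~\ref{thm:main}. The first step is to dispense with the
faithful clopen set.

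\begin{prop}
\label{prop:minimal} Let $G$ be a finitely generated, locally moving group of
homeomorphisms of $X$ satisfying~\eqref{eq:slow}. If $G$ acts minimally, then
it is residually finite.
\end{prop}

We keep the measure $\mu$ and the subgroup $R$ of the previous section, and we
assume that $R\neq 1$. Choose $\tau\in R$ and a nonempty clopen set $S$ with
$\tau S\cap S=\emptyset$. By Theorem~\ref{thm:faithful}, $S$ is not faithful.
So some nontrivial element preserves all the translates of $S$. Let $M$ be its
normal closure. The group $M$ preserves all these translates and is locally
moving. It is finitely generated by Lemma~\ref{lem:milnor}.

For $h\in M$, put
\begin{equation*}
  W(h)=\supp\langle h^M\rangle=M\cdot\supp h.
\end{equation*}
Let $\mathcal H$ be the set of nontrivial elements of $M_S$. For $h\in\mathcal
H$, we have $W(h)\subseteq S$. The saturated support $W(h)$ will play the role
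of the set $I$.

\begin{lem}
\label{lem:saturated} There are elements $h\in\mathcal H$ of arbitrarily large
length $\ell$ such that $W=W(h)$ has the following property. If
$\abs{g}\leq\ell/10$, then either $W\cap gW=\emptyset$ or $\mu(W\cap
gW)>\mu(W)/2$.
\end{lem}
\begin{proof}
The group $R$ acts trivially on every finite $G$-set, and it moves $S$. So the
orbit of $S$ is infinite. The Boolean algebra generated by this orbit then
contains infinitely many disjoint nonempty sets, hence nonempty sets of
arbitrarily small measure. By minimality, each of them has a translate that
meets $S$. The intersection is clopen and $M$-invariant, and it supports a
nontrivial element of $M$. Therefore $\mu(W(h))$ takes arbitrarily small values
on $\mathcal H$.

Given $\delta>0$, let $h$ minimize $\mu(W(h))\abs{h}^{1/10}$ among the elements
of $\mathcal H$ with $\mu(W(h))\leq\delta$. By~\eqref{eq:gap}, the minimum is
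attained, and $\ell=\abs{h}$ tends to infinity when $\delta\to 0$.

Suppose that $\abs{g}\leq\ell/10$ and that $W$ meets $gW$. The groups
$\Gamma_1=\langle h^M\rangle$ and $\Gamma_2=g\Gamma_1g^{-1}$ are normal in $M$,
and their supports are $W$ and $gW$. By Lemma~\ref{lem:double}(3), they do not
commute. As $\Gamma_2$ is normal in $M$, the element $h$ itself does not
centralize $\Gamma_2$. Apply Lemma~\ref{lem:milnor} to $ghg^{-1}$ and to a
fixed generating set of $M$. We find $h'\in\Gamma_2$, of length at most
$\ell+2\abs{g}+O(\ell^{1/11})$, such that $w=[h,h']\neq 1$. Then $\abs{w}\leq
5\ell$ if $\ell$ is large. Moreover $w\in\Gamma_1\cap\Gamma_2$, so $w\in\mathcal
H$ and $W(w)\subseteq W\cap gW$. The choice of $h$ gives
\begin{equation*}
  \mu(W\cap gW)\geq\mu(W(w))\geq 5^{-1/10}\mu(W)>\mu(W)/2. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:minimal}]
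Take $h$ and $W$ as in Lemma~\ref{lem:saturated}, with $\ell$ large. Say that
two translates of $W$ are equivalent if they intersect. By the lemma, this is
an equivalence relation on $B(\ell/20)W$. The number of classes is at most
$1/\mu(W)$, which is $O(\ell^{1/11})$ by~\eqref{eq:gap}.

Lemma~\ref{lem:schreier} provides a subgroup $H$ of finite index, with
generators of length $O(\ell^{1/11})$. By Lemma~\ref{lem:milnor}, the group
$\langle h^H\rangle$ is generated by elements $yhy^{-1}$, where $y$ is a
product of $O(\ell^{1/11})$ of these generators. For these $y$, we have
$\abs{y}=O(\ell^{2/11})$ and $yW\sim W$, and the sets $yW$ cover
$\supp\langle h^H\rangle$.

Since $\tau\in R\subseteq H$, the element $\tau h\tau^{-1}$ belongs to $\langle
h^H\rangle$. So $\tau W$ meets one of the sets $yW$, and by transitivity it
meets $W$. This is impossible, because $W\subseteq S$ and $\tau S\cap
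S=\emptyset$.
\end{proof}

It remains to remove the assumption of minimality. Let $G$ be as in
Theorem~\ref{thm:main}, and let $X_0$ be the closure of the union of the
minimal closed invariant subsets of $X$. We claim that $X_0=X$. Otherwise, some
$h\neq 1$ is supported in a clopen set disjoint from $X_0$. By
Lemma~\ref{lem:milnor}, the group $\langle h^G\rangle$ is generated by finitely
many conjugates of $h$, so its support lies in a compact set disjoint from
$X_0$. The closure of this support is nonempty and invariant, and it therefore
contains a minimal set. This contradicts the definition of $X_0$.

Now let $g\neq 1$. Its support is open, so $g$ acts nontrivially on some
minimal set $X'$. The group induced by $G$ on $X'$ is locally moving. In
particular, $X'$ has no isolated point and is a Cantor set. This group is a
quotient of $G$, so it satisfies~\eqref{eq:slow}, and it is residually finite
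by Proposition~\ref{prop:minimal}. Hence $g$ has nontrivial image in a finite
quotient of $G$, and Theorem~\ref{thm:main} is proved.

\begin{thebibliography}{BMRT}

\bibitem[BBS]{bbs}
L.~Babai, R.~Beals and \'A.~Seress, \emph{On the diameter of the symmetric
group: polynomial bounds}, Proc. 15th ACM-SIAM Symposium on Discrete Algorithms
(2004), 1108--1112.

\bibitem[BM]{bm}
B.~Bajorska and O.~Macedo\'nska, \emph{A note on groups of intermediate
growth}, Comm. Algebra \textbf{35} (2007), 4112--4115.

\bibitem[BMRT]{bmrt}
J.~Brum, N.~Matte Bon, C.~Rivas and M.~Triestino, \emph{Locally moving groups
and laminar actions on the line}, arXiv:2104.14678.

\bibitem[EMST]{emst}
S.~Eberhard, E.~Maini, L.~Sabatini and G.~Tracey, \emph{Diameter bounds for
arbitrary finite groups and applications}, arXiv:2604.15303.

\bibitem[GMT]{gmt}
E.~Gorokhovsky, N.~Matte Bon and O.~Tamuz, \emph{A quantitative Neumann lemma
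for finitely generated groups}, Israel J. Math. (2024).

\bibitem[Gou]{gouezel}
S.~Gou\"ezel, \emph{Almost every pair of interval exchange transformations does
not generate a free group}, arXiv:2610.29993.

\bibitem[Gri89]{gri89}
R.~Grigorchuk, \emph{On the Hilbert--Poincar\'e series of graded algebras
associated with groups}, Mat. Sb. \textbf{180} (1989), 207--225.

\bibitem[Gri91]{gri91}
R.~Grigorchuk, \emph{On growth in group theory}, Proc. International Congress
of Mathematicians (Kyoto, 1990), Math. Soc. Japan, 1991, 325--338.

\bibitem[Gri14]{gri14}
R.~Grigorchuk, \emph{On the gap conjecture concerning group growth}, Bull.
Math. Sci. \textbf{4} (2014), 113--128.

\bibitem[Gri26]{gri26}
R.~Grigorchuk, \emph{On the reduction of GAP Conjecture to certain classes of
groups and around}, arXiv:2611.16279.

\bibitem[Gro]{gromov}
M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math.
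IH\'ES \textbf{53} (1981), 53--73.

\bibitem[LM]{lm}
A.~Lubotzky and A.~Mann, \emph{On groups of polynomial subgroup growth},
Invent. Math. \textbf{104} (1991), 521--533.

\bibitem[Mil]{milnor}
J.~Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential
Geometry \textbf{2} (1968), 447--449.

\bibitem[Nek18]{nek18}
V.~Nekrashevych, \emph{Palindromic subshifts and simple periodic groups of
intermediate growth}, Ann. of Math. \textbf{187} (2018), 667--719.

\bibitem[Nek19]{nek19}
V.~Nekrashevych, \emph{Simple groups of dynamical origin}, Ergodic Theory
Dynam. Systems \textbf{39} (2019), 707--732.

\bibitem[ST]{st}
Y.~Shalom and T.~Tao, \emph{A finitary version of Gromov's polynomial growth
theorem}, Geom. Funct. Anal. \textbf{20} (2010), 1502--1547.

\bibitem[Wil]{wilson}
J.~S.~Wilson, \emph{The gap in the growth of residually soluble groups}, Bull.
Lond. Math. Soc. \textbf{43} (2011), 576--582.

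\end{thebibliography}

\end{document}
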